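\documentclass[11pt]{amsart}
\usepackage{amssymb}

\title[Global existence and vacuum formation in 1D]{The sharp threshold between global existence and vacuum formation for 1D barotropic Navier-Stokes equations with degenerate viscosities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bbr}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\begin{document}

\subjclass[2020]{35Q35, 76N10, 35B44}
\keywords{Global existence, Vacuum formation, Critical regularity, 1D barotropic Navier-Stokes system, Degenerate viscosity}

\begin{abstract}
We study the one-dimensional barotropic Navier-Stokes system with pressure $\rho^\gamma$, $\gamma>1$, and viscosity $\rho^\alpha$, for large data with positive density and arbitrary far-field states. For $0<\alpha\le\gamma$ and $s\ge1$, we show that all $H^s$ data generate global strong solutions if and only if
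$s\ge \frac12+\min\big(\alpha,\frac{2\alpha}{\alpha+1}\big)$.
No sign condition is imposed on the data. Below this threshold, we construct solutions whose density vanishes at one point in finite time. The construction works for every $\alpha>1/2$ and $\gamma>1$, and gives classical solutions when $\alpha>1$. In particular, global existence in $H^1$ holds exactly for $\alpha\le1/2$, and the critical space for the viscous shallow water equations is $H^{3/2}$. The existence part extends results of Kang-Vasseur and Burtea-Haspot.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

This paper concerns the Cauchy problem on $\bbr$ for the barotropic Navier-Stokes system
\begin{equation}\label{NS}
\left\{\begin{array}{l}
\rho_t+(\rho u)_x=0,\\
(\rho u)_t+(\rho u^2)_x+p(\rho)_x=(\mu(\rho)u_x)_x,
\end{array}\right.
\end{equation}
with the power laws
\begin{equation}\label{laws}
p(\rho)=\rho^\gamma,\quad\gamma>1,\qquad\qquad \mu(\rho)=\rho^\alpha,\quad\alpha>0.
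\end{equation}
The viscosity vanishes with the density. The main question for global existence is therefore whether a positive density can reach zero in finite time.

For constant viscosity it cannot: see Kazhikhov-Shelukhin \cite{KS} and Hoff-Smoller \cite{HoSm}. In the degenerate case, Mellet-Vasseur \cite{MV} used the Bresch-Desjardins entropy \cite{BD} to obtain global strong solutions for all $H^1$ data when $\alpha<1/2$. Haspot \cite{Haspot} treated $1/2<\alpha\le1$, $\gamma>\alpha+1/2$, for a Lipschitz initial density. Constantin-Drivas-Nguyen-Pasqualotto \cite{CDNP} reached $\alpha>1$ on the torus, for $\gamma\in[\alpha,\alpha+1]$ and smooth data satisfying
\begin{equation}\label{sign}
\partial_xu_0\le\rho_0^{\gamma-\alpha}.
\end{equation}
Kang-Vasseur \cite{KV} proved the corresponding theorem on the line, for $H^4$ data with two different far-fields. For a single far-field state, Burtea-Haspot \cite{BH} covered all $1/2<\alpha\le\gamma$ without \eqref{sign}. They assume instead a one-sided Lipschitz bound on the initial effective velocity
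\begin{equation}\label{h0}
h_0:=u_0+\rho_0^{\alpha-2}\partial_x\rho_0,
\end{equation}
which holds for $H^s$ data with $s>5/2$.

Each of these results for $\alpha>1/2$ asks for more than the $H^1$ regularity that suffices for local existence. To our knowledge, it was not known whether any such additional assumption is necessary. The one-dimensional singularities in \cite{LLX,CLY} are obtained assuming that vacuum is present. The closest result on its formation is due to Huang-Li \cite{HL}. For radial flows in a three-dimensional ball, with $1<\alpha<11.7$ and $2\alpha-1\le\gamma<3\alpha-1$, they construct positive solutions that develop vacuum on the wall.

Here we show that vacuum can form inside the fluid for every $\alpha>1/2$. In the whole range $\alpha\le\gamma$, we find the exact regularity that prevents it.

\subsection{Main results}
Given $\rho_\pm>0$ and $u_\pm\in\bbr$, fix smooth monotone functions $\bar\rho,\bar u$ equal to $\rho_\pm,u_\pm$ for $\pm x\ge1$. All initial data in this paper satisfy
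\begin{equation}\label{ini}
\rho_0-\bar\rho\in H^1(\bbr),\qquad u_0-\bar u\in H^1(\bbr),\qquad \inf\rho_0>0.
\end{equation}
A \emph{strong solution} on $[0,T]$ is a solution for which $\inf_{[0,T]\times\bbr}\rho>0$ and
\begin{equation}\label{class}
\begin{aligned}
&\rho-\bar\rho\in L^\infty(0,T;H^k(\bbr)),\\
&u-\bar u\in L^\infty(0,T;H^k(\bbr))\cap L^2(0,T;H^{k+1}(\bbr))
\end{aligned}
\end{equation}
holds with $k=1$. It is \emph{global} if this is true for every $T>0$. The critical H\"older exponent is
\[
\sigma_c(\alpha):=\min\Big(\alpha,\frac{2\alpha}{\alpha+1}\Big).
\]

\begin{theorem}\label{thm:global}
Let $\gamma>1$ and $0<\alpha\le\gamma$, and let $(\rho_0,u_0)$ satisfy \eqref{ini}. Assume that there is a constant $K$ such that, for all $x\in\bbr$ and $0<r\le1$,
\begin{align}
&|\rho_0(x+r)-\rho_0(x)|\le Kr^\alpha &&\mbox{if }\alpha<1,\label{H-}\\
&\frac1{r^2}\int_{x-r}^x\int_x^{x+r}\big(h_0(x_2)-h_0(x_1)\big)_+\,dx_2\,dx_1\le Kr^{\frac{\alpha-1}{\alpha+1}} &&\mbox{if }\alpha\ge1.\label{H+}
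\end{align}
Then \eqref{NS}-\eqref{laws} has a unique global strong solution. In particular, on each $[0,T]\times\bbr$ the density lies between two positive constants. If moreover $\rho_0-\bar\rho$ and $u_0-\bar u$ belong to $H^k(\bbr)$ for an integer $k\ge1$, then \eqref{class} holds with this $k$ for every $T>0$.
\end{theorem}

The second theorem has no restriction relating $\alpha$ and $\gamma$. We set
\[
\hat\alpha:=\frac{\alpha}{1+(\alpha-\gamma)_+}.
\]
Thus $\hat\alpha=\alpha$ if $\alpha\le\gamma$, and $\hat\alpha>1$ whenever $\alpha>1$.

\begin{theorem}\label{thm:vacuum}
Let $\gamma>1$, $\alpha>1/2$ and $1/2<\sigma<\sigma_c(\hat\alpha)$. There exist an odd function $u_0\in C_c^\infty(\bbr)$ and an even continuous function $\rho_0>0$, with $\rho_0-1$ compactly supported and smooth for $x\neq0$, such that the following holds.
\begin{itemize}
\item[(i)] $|\partial_x^i\rho_0(x)|\le C_i|x|^{\sigma-i}$ for all $i\ge1$ and $x\neq0$, and $\rho_0-1\in H^s(\bbr)$ for all $s<\sigma+\frac12$.
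\item[(ii)] The strong solution of \eqref{NS}-\eqref{laws} has a finite maximal time $T^*$, and
\[
\lim_{t\uparrow T^*}\rho(t,0)=0.
\]
\item[(iii)] There are $c,C>0$ such that $c\min\big(1,|x|^{\frac\sigma{\alpha-\sigma}}\big)\le\rho(t,x)\le C$ on $[0,T^*)\times\bbr$.
\end{itemize}
\end{theorem}

For $s\ge1$, we say that \emph{global existence holds in $H^s$} if, for any far-fields, every datum with $\rho_0-\bar\rho,\,u_0-\bar u\in H^s(\bbr)$ and $\inf\rho_0>0$ generates a global strong solution.

\begin{corollary}\label{cor}
Let $\gamma>1$, $\alpha>0$ and $s\ge1$.
\begin{itemize}
\item[(i)] If $\alpha\le\gamma$, global existence holds in $H^s$ if and only if $s\ge\frac12+\sigma_c(\alpha)$.
\item[(ii)] If $s\le3/2$, global existence holds in $H^s$ if and only if $\alpha\le s-\frac12$, whatever the value of $\gamma$.
\end{itemize}
\end{corollary}

\begin{remark}
The main theorem of \cite{KV} thus remains true without \eqref{sign} and without $\gamma\le\alpha+1$. The smallest admissible integer $k$ is then $1$ for $\alpha\le1/2$, $2$ for $1/2<\alpha\le3$, and $3$ for $\alpha>3$. Condition \eqref{H+} follows from a one-sided H\"older bound on $h_0$ with exponent $\frac{\alpha-1}{\alpha+1}$, where \cite{BH} requires the exponent $1$. (On the other hand, \cite{BH} allows $u_0\in L^2$.) By Theorem \ref{thm:vacuum}, the exponents in \eqref{H-} and \eqref{H+} cannot be lowered for any $\alpha>1/2$.
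\end{remark}

\begin{remark}
For $\alpha>1$ one can take $\sigma>1$ in Theorem \ref{thm:vacuum}. Then $\rho_0\in C^{1,\sigma-1}$, and the solution is classical for $0<t<T^*$ by Lemma \ref{lem:higher} below. One can also take $\sigma=1$ and restrict the solution to $x\ge0$. This gives vacuum at a wall from data that are smooth up to the wall, a one-dimensional counterpart of \cite{HL} valid for all $\alpha,\gamma>1$.
\end{remark}

\begin{remark}
For $\alpha>\gamma$ the picture is incomplete. Theorem \ref{thm:vacuum} disproves global existence in $H^s$ for $1\le s<\frac12+\frac{2\alpha}{2\alpha+1-\gamma}$. We do not decide what happens for larger $s$, and in particular for $C^\infty$ data on the line.
\end{remark}

\section{Proof of Theorem \ref{thm:global}}

\subsection{Idea of proof}
Along each particle path, $\theta=\rho^\alpha/\alpha$ solves the equation $\theta_t=-w-p$, where $w=\mu u_x-p$ is the active potential of \cite{CDNP}. For given $w$, this ordinary differential equation is a contraction. For $\alpha<1$ we use this to propagate the $C^\alpha$ norm of $\theta$. A finite mass of fluid around a zero of $\theta$ would then fill an infinite volume, which the energy forbids.

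For $\alpha\ge1$, the argument of \cite{BH} needs a one-sided bound on second derivatives, which our data do not have. We therefore keep the true $w$ and solve the same ordinary differential equation from a regularized initial value, at distance $\delta$ from $\theta_0$. If this value lies \emph{below} $\theta_0$, every error in the computation of \cite{BH} has the favorable sign. At the critical exponent, the outcome is that $\inf\theta$ needs a time independent of $\delta$ to fall from $4\delta$ to $2\delta$.

\subsection{Approximate viscosity and the maximal solution}
In this subsection and the next, $\alpha>0$ and $\gamma>1$ are arbitrary. As in \cite{KV}, we start from the theorem of Mellet-Vasseur, of which we need the following special case (see also \cite[Proposition 2.1]{KV}).

\begin{proposition}[\cite{MV}]\label{prop:mv}
Let $\tilde\mu$ be a smooth positive function on $[0,\infty)$, constant near $0$ and near $\infty$. For data satisfying \eqref{ini}, the system \eqref{NS} with $p=\rho^\gamma$ and $\mu=\tilde\mu$ has a strong solution on every interval $[0,T]$, and this solution is unique.
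\end{proposition}

We apply this with $\tilde\mu(\rho)=\rho^\alpha$ on $[1/N,N]$, for larger and larger $N$. The density of a strong solution is continuous in time with values in $L^\infty$. Hence \eqref{NS}-\eqref{laws} has a unique strong solution on a maximal interval $[0,T^*)$, and
\begin{equation}\label{criterion}
T^*<\infty\quad\Longrightarrow\quad\sup_{t<T^*}\big(\|\rho(t)\|_{L^\infty}+\|1/\rho(t)\|_{L^\infty}\big)=\infty.
\end{equation}

\subsection{Mass coordinates and higher regularity}
Let $X(t)$ be the particle path with $X(0)=0$, and let $y=\int_{X(t)}^x\rho(t,x')dx'$. From now on the unknowns are functions of $(t,y)$. We write
\[
v=\frac1\rho,\qquad\theta=\frac{\rho^\alpha}\alpha,\qquad n=1+\frac1\alpha,\qquad\beta=\frac\gamma\alpha,
\]
\[
a=\rho^{\alpha+1}=(\alpha\theta)^n,\qquad p=P(\theta)=(\alpha\theta)^\beta.
\]
The system becomes
\begin{equation}\label{lag}
v_t=u_y,\qquad u_t=w_y,\qquad w=au_y-p,\qquad \theta_t=-au_y.
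\end{equation}
Following the classical idea of integrating the momentum equation along particles \cite{KS}, we introduce
\[
\Phi(t,y)=\int_0^yu_0\,dy'+\int_0^tw(s,y)\,ds,\qquad \Psi=\Phi+\theta .
\]
Then $\Phi_y=u$, and $h:=\Psi_y=u+\theta_y$ is the effective velocity, with initial value \eqref{h0}. By \eqref{lag},
\begin{equation}\label{Psi}
\Psi_t=-P(\Psi-\Phi),\qquad\qquad h_t=-P'(\theta)(h-u).
\end{equation}
The next lemma is proved in Appendix \ref{app}. Part (i) is of the same nature as \cite[Lemma 2.1]{KV}.

\begin{lemma}\label{lem:higher}
Let $T<T^*$.
\begin{itemize}
\item[(i)] If $\rho_0-\bar\rho,\,u_0-\bar u\in H^k(\bbr)$ for an integer $k\ge1$, then \eqref{class} holds.
\item[(ii)] If $\partial_xu_0$ is H\"older continuous, then $u_y$ is continuous on $[0,T]\times\bbr$, and $u_t=w_y$ and $w_{yy}$ are continuous for $t>0$. If also $h_0$ is continuous on an open set $O$, then $h$, $\theta_y$ and $u_{yy}$ are continuous on $(0,T]\times O$.
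\end{itemize}
\end{lemma}

\begin{lemma}\label{lem:osc}
For all $t<T^*$ and $y,y'\in\bbr$,
\[
|\theta(t,y)-\theta(t,y')|\le|\theta_0(y)-\theta_0(y')|+2\sup_{s\le t}\Big|\int_{y'}^yu(s,z)\,dz\Big|.
\]
\end{lemma}
\begin{proof}
Let $A=\Psi(\cdot,y)-\Psi(\cdot,y')$ and $B=\Phi(\cdot,y)-\Phi(\cdot,y')$. Since $P$ is increasing, \eqref{Psi} gives $A'=-\lambda(t)(A-B)$ with $\lambda\ge0$. Hence
\[
|A(t)|\le\max\Big(|A(0)|,\sup_{[0,t]}|B|\Big)\le|\theta_0(y)-\theta_0(y')|+\sup_{[0,t]}|B|.
\]
The quantity to be estimated is $|A(t)-B(t)|$.
\end{proof}

\subsection{Upper bound for the density}
For the rest of this section we assume the hypotheses of Theorem \ref{thm:global}. We fix $T<\infty$ and consider $t<\min(T,T^*)$. Constants may depend on $T$, $\alpha$, $\gamma$ and the data.

\begin{proposition}\label{prop:upper}
We have $\rho\le C$, and $\int_Iv\,dy\le C$ for every interval $I$ of length one.
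\end{proposition}
\begin{proof}
We recall the relative energy estimate of \cite{MV}. Let $\Pi(\rho)=p(\rho)/(\gamma-1)$, $\Pi(\rho|\bar\rho)=\Pi(\rho)-\Pi(\bar\rho)-\Pi'(\bar\rho)(\rho-\bar\rho)$, and
\[
\mathcal E(t)=\int_\bbr\Big(\frac12\rho(u-\bar u)^2+\Pi(\rho|\bar\rho)\Big)dx.
\]
From \eqref{NS},
\begin{equation}\label{energy}
\begin{aligned}
\mathcal E'+\int_\bbr\mu u_x^2\,dx={}&\int_{-1}^1\Big[\big(\mu u_x-p-\rho u(u-\bar u)\big)\bar u_x-\rho u\,\Pi'(\bar\rho)_x\Big]dx\\
&+p(\rho_+)u_+-p(\rho_-)u_-.
\end{aligned}
\end{equation}
Since $\alpha\le\gamma$, we have $\rho+\mu+p\le C(1+\Pi(\rho|\bar\rho))$. Young's inequality gives $\mathcal E'\le C(1+\mathcal E)$, so $\mathcal E\le C$. Now $dx=v\,dy$ and
\[
v\,\Pi(\rho|\bar\rho)=\frac{\rho^{\gamma-1}-\gamma\bar\rho^{\gamma-1}}{\gamma-1}+\bar\rho^\gamma v.
\]
Therefore $\int_I(u^2+v+\rho^{\gamma-1})\,dy\le C$. In particular $\theta\le C$ at some point of $I$, and Lemma \ref{lem:osc} bounds the oscillation of $\theta$ on $I$.
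\end{proof}

\subsection{Lower bound for the density when $\alpha<1$}
Combining high moments of $u$ with a bound on the volume is a known device; see for instance \cite{JXZ}. Lemma \ref{lem:osc} allows us to use it at the endpoint exponent.

\begin{proposition}\label{prop:low-}
If $\alpha<1$, then $\rho\ge c>0$.
\end{proposition}
\begin{proof}
Take an even integer $q$ with $1-1/q\ge\alpha$, and let $\xi(y)=e^{-|y-y_0|}$. Multiplying $u_t=(au_y-p)_y$ by $\xi u^{q-1}$ and using Young's inequality, we find
\[
\frac d{dt}\int\xi u^q\,dy\le C\int\xi\Big(au^q+\frac{p^2}au^{q-2}+p|u|^{q-1}\Big)dy\le C\int\xi(1+u^q)\,dy.
\]
Here $a$, $p$ and $p^2/a=\rho^{2\gamma-\alpha-1}$ are bounded by Proposition \ref{prop:upper}. So $u$ is bounded in $L^q(I)$, uniformly over unit intervals $I$.

Since the initial change of variables is bi-Lipschitz, Lemma \ref{lem:osc} and \eqref{H-} give $\theta(t,y+z)\le\theta(t,y)+Cz^\alpha$ for $0\le z\le1$. Hence $\rho(t,y+z)\le C(\rho(t,y)+z)$, and
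\[
C\ge\int_0^1v(t,y+z)\,dz\ge c\log\Big(1+\frac1{\rho(t,y)}\Big).\qedhere
\]
\end{proof}

\subsection{Lower bound for the density when $\alpha\ge1$}
We first regularize $\Psi_0=\Psi(0,\cdot)$. As \eqref{H+} is one-sided, mollification alone does not suffice. We use a concave envelope, in the spirit of the stability theorem for convex functions of Hyers-Ulam \cite{HU}.

\begin{lemma}\label{lem:approx}
Let $\alpha\ge1$. There is $K_1$ such that for every $\delta>0$ one can find $\tilde\Psi_0\in C^\infty(\bbr)$ with
\[
\Psi_0-\delta\le\tilde\Psi_0\le\Psi_0,\qquad\tilde\Psi_0''\le K_1\delta^{-1/\alpha}.
\]
\end{lemma}
\begin{proof}
Let $\sigma=2\alpha/(\alpha+1)\in[1,2)$, and write $\Delta_rf(y)=f(y+r)+f(y-r)-2f(y)$. For all $y$ and all $r>0$,
\[
\Delta_r\Psi_0(y)=\frac1r\int_{y-r}^y\int_y^{y+r}\big(h_0(y_2)-h_0(y_1)\big)\,dy_2\,dy_1\le Cr^\sigma.
\]
For small $r$ this follows from \eqref{H+} by the increasing bi-Lipschitz change of variables. For the other $r$ it holds because $\theta_0$ and $u_0$ are bounded and $\sigma\ge1$.

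Since $(2-\sigma)/\sigma=1/\alpha$, Young's inequality gives $Cr^\sigma\le\lambda r^2+\delta/2$ with $\lambda=K_1\delta^{-1/\alpha}$. Thus $f=\Psi_0-\lambda y^2/2$ satisfies $\Delta_rf\le\delta/2$.

Let $\ell$ be the chord of $f$ over a compact interval, and let $\ell-f$ attain its maximum $N$ over that interval at $y$. If $r$ is the distance from $y$ to the nearer endpoint, then $\Delta_rf(y)\ge2N-N-0=N$. So $N\le\delta/2$, and the concave envelope $\hat f$ of $f$ satisfies $f\le\hat f\le f+\delta/2$.

The function $\hat f+\lambda y^2/2$ lies between $\Psi_0$ and $\Psi_0+\delta/2$, and its second derivative is at most $\lambda$. As $\Psi_0$ is uniformly continuous, a fine enough mollification of it lies between $\Psi_0-\delta/4$ and $\Psi_0+3\delta/4$. We subtract $3\delta/4$.
\end{proof}

\begin{proposition}\label{prop:low+}
If $1\le\alpha\le\gamma$, then $\rho\ge c>0$.
\end{proposition}
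\begin{proof}
The function $m(t)=\inf_y\theta(t,y)$ is continuous. Let $0<\delta\le m(0)/4$. Suppose that $m$ first equals $4\delta$ at time $t_1$, and first equals $2\delta$ at time $t_2<\min(T,T^*)$. We claim that
\begin{equation}\label{halving}
t_2-t_1\ge1/C_1,\qquad\mbox{with $C_1$ independent of $\delta$}.
\end{equation}
Applied to $\delta=2^{-i}m(0)$, $i\ge2$, this gives $m(t)\ge2^{-1-C_1t}m(0)$ and proves the proposition.

\smallskip\noindent{\bf Step 1) An auxiliary density.}
For each $y$, let $d$ solve
\[
d_t=P(\theta)-P(\theta+d),\qquad d(0,y)=\tilde\Psi_0(y)-\Psi_0(y).
\]
Since $\theta\ge2\delta$ on $[0,t_2]$ and $P$ is increasing, $d$ exists on $[0,t_2]$ and
\begin{equation}\label{d}
-\delta\le d\le0,\qquad d_t\ge0.
\end{equation}
Set $\tilde\theta=\theta+d\ge\delta$ and $\tilde\Psi=\Phi+\tilde\theta$. Then
\[
\tilde\Psi_t=-P(\tilde\Psi-\Phi),\qquad\tilde\Psi(0,\cdot)=\tilde\Psi_0.
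\]
The initial value is smooth, $\Phi$ and $\Phi_y=u$ are continuous, and $\Phi_{yy}=v_t$ belongs to $L^2(0,t_2;C_b(\bbr))$. So we may differentiate this equation twice in the parameter $y$. As $\beta\ge1$, $P$ is convex, and $g=\tilde\Psi_{yy}$ satisfies
\begin{equation}\label{g}
g_t=-P'(\tilde\theta)(g-v_t)-P''(\tilde\theta)\tilde\theta_y^2\le-P'(\tilde\theta)(g-v_t).
\end{equation}

\smallskip\noindent{\bf Step 2) A one-sided bound.}
Let $v_*>0$ be the lower bound for $v$ given by Proposition \ref{prop:upper}, and define
\[
H(t,y)=\int_{v_*}^{v(t,y)}P'\Big(\frac{z^{-\alpha}}\alpha+d(t,y)\Big)dz.
\]
When $d=0$, the quantity $g-H$ is, up to a constant, the effective pressure of \cite{BH}. The argument of $P'$ lies between $\tilde\theta$ and $v_*^{-\alpha}/\alpha$, so $0\le H\le Cv$. Since $P''\ge0$ and $d_t\ge0$, we have $H_t\ge P'(\tilde\theta)v_t$. Together with \eqref{g},
\[
(g-H)_t\le-P'(\tilde\theta)g\le-P'(\tilde\theta)(g-H).
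\]
Initially $g-H\le K_1\delta^{-1/\alpha}$, and this bound persists. Hence
\begin{equation}\label{g-bound}
g\le K_1\delta^{-1/\alpha}+Cv\qquad\mbox{on }[0,t_2]\times\bbr.
\end{equation}

\smallskip\noindent{\bf Step 3) The minimum principle.}
By \eqref{lag}, \eqref{d}, \eqref{g-bound} and $av=\alpha\theta$,
\begin{equation}\label{super}
\tilde\theta_t\ge\theta_t=a\tilde\theta_{yy}-ag\ge a\tilde\theta_{yy}-C\theta^{1+1/\alpha}\delta^{-1/\alpha}-C\theta.
\end{equation}
Let $\tilde m(t)=\inf_y\tilde\theta(t,y)$. It is absolutely continuous, because $\tilde\theta_t\in L^2(0,t_2;C_b(\bbr))$. The limits of $\theta$ at $y=\pm\infty$ are at least $m(0)\ge4\delta$, so the infimum is attained at some $y_t$ whenever $\tilde m(t)<3\delta$. For almost every such $t$, we have $\tilde m'(t)=\tilde\theta_t(t,y_t)$, and at $(t,y_t)$ we have $\tilde\theta_{yy}\ge0$ and $\theta\le4\delta$. So \eqref{super} gives $\tilde m'(t)\ge-C_1\delta$. Since $\tilde m(t_1)\ge3\delta$ and $\tilde m(t_2)\le2\delta$, we obtain \eqref{halving}.
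\end{proof}

\subsection{Conclusion}
By Propositions \ref{prop:upper}, \ref{prop:low-} and \ref{prop:low+}, both $\rho$ and $1/\rho$ are bounded for $t<\min(T,T^*)$, for any finite $T$. Then \eqref{criterion} gives $T^*=\infty$. The $H^k$ regularity follows from Lemma \ref{lem:higher}(i), and Theorem \ref{thm:global} is proved.

\section{Proof of Theorem \ref{thm:vacuum}}

\subsection{Idea of proof}
We take a symmetric expanding flow whose effective velocity is close to
\[
h_*(y):=\sigma y^{\sigma-1},\qquad0<y\le1.
\]
Then $\theta$ behaves like $\theta(t,0)+|y|^\sigma$. Since $\sigma<\alpha$, such a neck can hold only a finite volume, even when $\theta(t,0)=0$. The same obstruction drives the boundary vacuum in \cite{HL} and the breakup of inertialess filaments in \cite{Renardy}.

We must show that the neck keeps stretching, and does so fast enough that the pressure has no time to change $h$. For this we bound $u=\Phi_y$ from below by a small multiple of a function of $y$ and of the potential itself, in the manner of Friedman-McLeod \cite{FM}. Such a barrier follows the width of the neck automatically. At $y=0$ it yields $\theta_t\le-c\theta^\nu$ with $\nu<\min(1,\beta)$. The inequality $\nu<1$ gives vacuum in finite time, and $\nu<\beta$ controls the pressure.

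\subsection{Scaling and exponents}
If $(\rho,u)$ solves \eqref{NS} with pressure $\kappa\rho^\gamma$, then $\big(\rho(\lambda^2t,\lambda x),\lambda u(\lambda^2t,\lambda x)\big)$ solves it with pressure $\lambda^2\kappa\rho^\gamma$. It is therefore enough to prove the theorem with
\[
p=P(\theta)=\kappa(\alpha\theta)^\beta
\]
for one value $\kappa\in(0,1]$. The criterion \eqref{criterion}, the identities \eqref{lag}, \eqref{Psi}, \eqref{energy}, and Lemmas \ref{lem:higher} and \ref{lem:osc} hold for this pressure.

Note that $1/\hat\alpha=n-\min(1,\beta)$, and that $\sigma<\sigma_c(\hat\alpha)$ means $\sigma/\hat\alpha<\min(1,2-\sigma)$. In particular $\sigma<\min(2,\alpha)$. We fix
\[
j=\frac{2-\sigma}\sigma\quad\mbox{if }\sigma>1,\qquad\qquad j\in\Big(\frac1{\hat\alpha},\,\min\Big(n,\frac1\sigma\Big)\Big)\quad\mbox{if }\sigma\le1,
\]
and put $J=j\sigma$, $\nu=n-j$ and $\omega=\sigma(1-\nu)$. In both cases
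\begin{equation}\label{exponents}
0<J<1,\qquad J\le2-\sigma,\qquad0<\nu<\min(1,\beta).
\end{equation}
Until Subsection \ref{sec:end}, the constants $c,C>0$ depend only on $\alpha,\gamma,\sigma,j$.

\subsection{The initial data}
Let $r,\eta\in(0,1/4]$. Fix a smooth even function $0\le\chi\le1$, equal to $1$ on $[-2,2]$ and supported in $[-3,3]$. Define
\[
U(y)=\frac{y}{16\,(y^2+r^2)^{J/2}},\qquad\theta_0(y)=\chi(y)\Big(r^\sigma+|y|^\sigma-\int_0^yU\Big)+\frac{1-\chi(y)}\alpha.
\]
For $|y|\le3$ we have $0\le\int_0^yU\le|y|^{2-J}/16\le|y|^\sigma/3$. Hence $\theta_0>0$, and
\begin{equation}\label{theta0}
c\min(1,|y|^\sigma)\le\theta_0\le C,\qquad\|\theta_0\|_{C^{1/2}(\bbr)}\le C,\qquad\int_{-3}^3v_0\,dy\le C,
\end{equation}
where the last bound uses $\sigma<\alpha$. The Eulerian coordinate is $x=\int_0^yv_0$.

As a function of $x$, $\chi U$ is odd, compactly supported and $C^1$. We mollify it in $x$ to get an odd function $u_0$, smooth in $x$ and supported in $|y|\le4$, with $\|\partial_y(u_0-\chi U)\|_{L^\infty}\le\eta/100$. On $(0,1]$ we have $U\ge y/32$, $h_*\ge y/2$ and $h_0=h_*+u_0-U$. Therefore
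\begin{equation}\label{u0}
\frac12U\le u_0\le\frac32U\le\frac3{32}y^{1-J},\qquad|h_0-h_*|\le\frac\eta2h_*\qquad\mbox{on }(0,1].
\end{equation}

Since $\sigma>1/2$, the data satisfy \eqref{ini} with $\bar\rho=1$ and $\bar u=0$. By uniqueness, $\theta$ and $w$ are even in $y$ and $u$ is odd. The particle $y=0$ stays at $x=0$. Lemma \ref{lem:higher}(ii) justifies the pointwise computations below.

\subsection{Uniform bounds away from the origin}

\begin{lemma}\label{lem:outer}
There is $t_0\in(0,1]$, independent of $r,\eta,\kappa$, such that for $t<\min(t_0,T^*)$,
\[
\theta\le C\ \mbox{ on }\bbr,\qquad\theta\ge c\ \mbox{ for }|y|\ge\frac12,\qquad\frac1{128}\le u(t,1)\le\frac18.
\]
\end{lemma}
\begin{proof}
The right-hand side of \eqref{energy} now vanishes, and $\mathcal E(0)\le C$ by \eqref{theta0}. Thus
\begin{equation}\label{energy2}
\int_\bbr u^2\,dy+\int_0^t\int_\bbr au_y^2\,dy\,ds\le C.
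\end{equation}
By Lemma \ref{lem:osc}, $|\theta(t,y)-\theta(t,y')|\le C|y-y'|^{1/2}$.

Let $|y|\ge1/2$ and $\ell=t^{1/2}\le1/4$. We test $v_t=u_y$ against a nonnegative bump of integral one supported in $[y-\ell,y+\ell]$. This gives a point $y'$ of that interval where
\[
|v(t,y')-v_0(y')|\le Ct\ell^{-3/2}=Ct^{1/4}.
\]
As $c\le v_0(y')\le C$, it follows for small $t$ that $|\theta(t,y)-\theta_0(y)|\le Ct^{1/4}$. Together with the H\"older bound, this proves the first two assertions.

On $I=(1/2,2)$ we now have $c\le a\le C$ and $P'(\theta)\le C$. By \eqref{Psi} and \eqref{energy2}, $\theta_y=h-u$ is bounded in $L^\infty_tL^2(I)$, and $u$ is bounded in $L^2_tH^1(I)$. Take $\chi_1\in C_c^\infty(I)$ with $\chi_1(1)=1$. Then $z=\chi_1u$ solves
\[
z_t-az_{yy}=a_yz_y+R,\qquad R=-2a\chi_1'u_y-(a\chi_1')_yu-\chi_1p_y,
\]
and $R$ is bounded in $L^2_tL^2_y$. We multiply by $-z_{yy}$ and use
\[
\|a_yz_y\|_{L^2}^2\le C\|z_y\|_{L^\infty}^2\le C\|z_y\|_{L^2}\|z_{yy}\|_{L^2}.
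\]
Gr\"onwall's lemma bounds $z$ in $L_t^\infty H^1\cap L^2_tH^2$, and hence $z_t$ in $L^2_tL^2_y$. By interpolation, $|u(t,1)-u_0(1)|\le Ct^{1/4}$. Since $1/64\le u_0(1)\le3/32$, the last assertion follows.
\end{proof}

\subsection{The barriers}
Let $\Omega=\{(y,\psi):y>0,\ \psi\in\bbr\}\cup\{(0,\psi):\psi>0\}$, and put $D=y^\sigma+\psi_+$.

\begin{lemma}\label{lem:F}
There are a smooth function $F(y,\psi)$ on $\Omega$ and a number $j'<n$ such that $F=y\psi^{-j}$ when $y^\sigma\le\psi$, and, for $y>0$,
\begin{gather}
cyD^{-j}\le F\le CyD^{-j},\qquad F_y\ge cD^{-j},\qquad F_\psi\le0,\label{F1}\\
|F_{y\psi}|\le CD^{-j-1},\qquad|F_{\psi\psi}|\le CyD^{-j-2},\qquad F_{yy}\ge-j'\,\frac{h_*}D\,F_y.\label{F2}
\end{gather}
\end{lemma}
\begin{proof}
As $j<n$, we can fix $L>1$ such that
\[
j':=\Big(1+\frac1L\Big)\Big(j+\frac{\sigma}{L(1-J)}\Big)<n.
\]
Choose a smooth function $Z$ with $Z(s)=0$ for $s\le\log L$, $0\le Z''\le1/L$, and $Z'(s)=j$ for large $s$. For $\psi>0$ set
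\[
F(y,\psi)=y\,\psi^{-j}\exp\big(-Z(\log(y^\sigma/\psi))\big).
\]
Then $F=y\psi^{-j}$ for $y^\sigma\le L\psi$. Also, for some constants $L',c_1>0$, we have $F=c_1y^{1-J}$ for $y^\sigma\ge L'\psi$, and we use this formula for $\psi\le0$ too. Differentiation gives
\[
yF_y=(1-\sigma Z')F\ge(1-J)F,\qquad\psi F_\psi=(Z'-j)F\le0,
\]
\[
-\frac{yF_{yy}}{F_y}=\sigma Z'+\frac{\sigma^2Z''}{1-\sigma Z'}\le\sigma\Big(j+\frac\sigma{L(1-J)}\Big).
\]
Where $F_{yy}\ne0$ we have $y^\sigma\ge L\psi$, and so $\sigma/y=h_*/y^\sigma\le(1+1/L)h_*/D$. This proves the bound on $F_{yy}$. The other bounds are clear in the two regions where $F$ is explicit. In between, they follow from $F(\lambda y,\lambda^\sigma\psi)=\lambda^{1-J}F(y,\psi)$ and compactness.
\end{proof}

We shall evaluate $F$ and $D$ at
\[
\psi(t,y):=m(t)-\int_0^yu(t,y')\,dy',\qquad\mbox{where now }\ m(t):=\theta(t,0).
\]
By \eqref{lag},
\begin{equation}\label{psi}
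\theta=\psi+\int_0^yh\,dy',\qquad\psi_y=-u,\qquad\psi_t=-au_y+P(\theta)-P(m).
\end{equation}

We also need an upper barrier $G$ and a constant $c_0$. If $\sigma\le1$, we take $G=1/4$ and $c_0=1/4$. If $\sigma>1$, we take parameters $M\ge1$ and $0<b\le1/2$, and set
\[
G=(1-q)h_*,\qquad q(t,y)=b\exp\Big(-\frac{My^\omega}{y^\omega+m(t)^{1-\nu}}\Big),\qquad c_0=\frac b2e^{-M}.
\]
In both cases
\begin{equation}\label{G}
\frac14y^{1-J}\le G\le(1-2c_0)h_*\qquad\mbox{on }(0,1].
\end{equation}

\begin{proposition}\label{prop:trap}
One can choose $\eps>0$, then $M$ and $b$ (if $\sigma>1$), then $\eta\le c_0$, and then $\kappa$, all independent of $r$, so that for $t<\min(t_0,T^*)$ and $0<y\le1$,
\begin{equation}\label{trap}
|h-h_*|\le\eta h_*,\qquad\eps F(y,\psi)\le u\le G.
\end{equation}
Moreover, for these $t$ and $y$,
\begin{equation}\label{decay}
\theta\ge m+c_0y^\sigma,\qquad m'\le-\eps\alpha^nm^\nu.
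\end{equation}
\end{proposition}
\begin{proof}
{\bf Step 1) The continuity argument.}
Since $u(t,0)=0$ and $u_y$ is continuous, the ratios $u/F$ and $u/G$ extend continuously to $y=0$, with values $u_y(t,0)m^j$ and $0$. The ratio $u/h_*$ is bounded on compact time intervals, so \eqref{Psi} shows that $\sup_{(0,1]}|h/h_*-1|$ is continuous in $t$.

At $t=0$, \eqref{u0} gives $\psi\ge r^\sigma-y^\sigma/2$. Hence $D\ge(r^\sigma+y^\sigma)/2$ and $F\le CU$, so $u_0\ge2\eps F$ for small $\eps$. Also $u_0\le G/2$ and $|h_0/h_*-1|\le\eta/2$.

If \eqref{trap} fails, there is thus a first time $t_1\in(0,\min(t_0,T^*))$ at which
\begin{equation}\label{three}
\sup_{(0,1]}\Big|\frac h{h_*}-1\Big|=\eta,\qquad\mbox{or}\qquad\min_{[0,1]}\frac uF=\eps,\qquad\mbox{or}\qquad\max_{[0,1]}\frac uG=1.
\end{equation}
As long as \eqref{trap} holds, we have $u\ge0$ and $\psi\le m$, and \eqref{G} gives
\begin{equation}\label{slope}
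c_0h_*\le\theta_y=h-u\le2h_*.
\end{equation}
Also $u_y(t,0)\ge\eps m^{-j}$ and $m'=-(\alpha m)^nu_y(t,0)$. So \eqref{trap} implies \eqref{decay}. In particular $m\le1$, and by \eqref{psi},
\begin{equation}\label{size}
c_0D\le\theta\le(1+\eta)D\le(1+\eta)(m+y^\sigma)\le3.
\end{equation}
It remains to exclude each case in \eqref{three}.

\smallskip\noindent{\bf Step 2) The effective velocity.}
If $\beta\ge1$, then $P'(\theta)\le C\kappa$. If $\beta<1$, then $P'(\theta)\le C\kappa m^{\beta-1}$, and \eqref{decay} gives
\[
\int_0^{t_1}m^{\beta-1}dt\le\frac C\eps\int_0^1s^{\beta-\nu-1}ds\le\frac C\eps,
\]
because $\nu<\beta$. In both cases \eqref{Psi} and \eqref{slope} yield $|h-h_0|\le C\kappa\eps^{-1}h_*$. For small $\kappa$ we get $|h-h_*|\le\frac34\eta h_*$, which excludes the first case.

\smallskip\noindent{\bf Step 3) The lower barrier.}
Suppose that $u/F=\eps$ at $(t_1,y)$. For small $\eps$, Lemma \ref{lem:outer} and \eqref{F1} rule out $y=1$.

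Let $0<y<1$, and put $W=u-\eps F(y,\psi)$. At this point $W=W_y=0$, $W_{yy}\ge0$ and $W_t\le0$. By \eqref{psi},
\[
u_y=\eps(F_y-F_\psi u)\ge\eps F_y,\qquad u_{yy}\ge\eps\big(F_{yy}-2F_{y\psi}u+F_{\psi\psi}u^2-F_\psi u_y\big).
\]
We insert these into the momentum equation
\begin{equation}\label{mom}
u_t=au_{yy}+\theta_y\Big(\frac{na}\theta u_y-P'(\theta)\Big),
\end{equation}
and compute $W_t=u_t-\eps F_\psi\psi_t$. The two terms containing $aF_\psi u_y$ cancel, and $-\eps F_\psi(P(\theta)-P(m))\ge0$. Hence
\[
W_t\ge\eps a\Big[F_{yy}+\frac{n\theta_y}\theta F_y-2|F_{y\psi}|u-|F_{\psi\psi}|u^2\Big]-P'(\theta)\theta_y.
\]
By \eqref{F1} and \eqref{exponents}, $u=\eps F\le C\eps y^{1-J}\le C\eps h_*$. So $\theta_y\ge(1-\eta-C\eps)h_*$. Using \eqref{F1}, \eqref{F2}, \eqref{size} and $yh_*\le2D$, we see that the bracket is at least
\[
\Big(n\,\frac{1-\eta-C\eps}{1+\eta}-j'-C\eps\Big)\frac{h_*}DF_y\ \ge\ \frac{n-j'}2\,\frac{h_*}DF_y
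\]
for small $\eps$ and $\eta$. Since $D\le\theta/c_0$, $\theta\le3$ and $\beta>\nu$, we conclude that
\[
W_t\ge c\eps\theta^nD^{-j-1}h_*-C\kappa\theta^{\beta-1}h_*\ge\big(c\eps c_0^{j+1}-C\kappa\big)\theta^{\nu-1}h_*.
\]
This is positive for small $\kappa$, a contradiction.

Finally let $y=0$, so that $u_y(t_1,0)=\eps m^{-j}$. As $w$ is even and $C^2$, we have $w(t_1,y)-w(t_1,0)=O(y^2)$. Expanding $u_y=(w+P(\theta))/(\alpha\theta)^n$ as $y\downarrow0$ gives
\[
u_y(t_1,y)-u_y(t_1,0)=\Big(\frac{P'(m)}{(\alpha m)^n}-n\eps m^{-j-1}+o(1)\Big)(\theta-m)+O(y^2).
\]
Here $P'(m)(\alpha m)^{-n}\le C\kappa m^{-j-1}$, and $\theta-m\ge c_0y^\sigma$ with $\sigma<2$. If $\kappa$ is small, the right-hand side is therefore negative for all small $y>0$. For such $y$ we get $u<\eps ym^{-j}\le\eps y\psi^{-j}=\eps F$, which contradicts \eqref{trap}.

\smallskip\noindent{\bf Step 4) The upper barrier.}
Suppose that $u/G=1$ at $(t_1,y)$. Then $y>0$, and $y<1$ by Lemma \ref{lem:outer} and \eqref{G}. At this point $u_y=G_y$, $u_{yy}\le G_{yy}$ and $u_t\ge G_t$.

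If $\sigma\le1$, then $G$ is constant, and \eqref{mom} gives $u_t\le-P'(\theta)\theta_y<0=G_t$. This is a contradiction.

Let $\sigma>1$. Then $h_*$ is increasing and strictly concave, and $q+|yq_y|+|y^2q_{yy}|\le CM^2b$. Once $b$ is small in terms of $M$, we therefore have
\[
0<G_y\le Ch_*/y,\qquad G_{yy}\le-ch_*/y^2,
\]
with constants independent of $M$ and $b$. At the contact point, $0<\theta_y\le(q+\eta)h_*\le2qh_*$. So \eqref{mom} gives
\[
u_t\le\frac{ah_*}{y^2}\Big(-c+Cq\frac{y^\sigma}\theta\Big).
\]
On the other hand, $(m^{1-\nu})'\le-c\eps$ by \eqref{decay}, and thus
\[
G_t\ge cM\eps\,qh_*\frac{y^\omega}{(y^\omega+m^{1-\nu})^2}>0.
\]
If $y^\sigma\le m$, then $y^\sigma\le\theta$, and $u_t<0$ for small $b$. If $y^\sigma>m$, then $m^{1-\nu}<y^\omega$ and $\theta\le3y^\sigma$. Since $\omega=2-\sigma-\sigma/\alpha$ in the present case,
\[
u_t\le Cqh_*\theta^{1/\alpha}y^{\sigma-2}\le Cqh_*y^{-\omega},\qquad G_t\ge cM\eps\,qh_*y^{-\omega}.
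\]
With $M$ a large multiple of $1/\eps$, we obtain $u_t<G_t$ in both situations. This contradiction ends the proof.
\end{proof}

\subsection{Conclusion}\label{sec:end}
Fix the parameters of Proposition \ref{prop:trap}. By \eqref{decay},
\[
0<m(t)^{1-\nu}\le r^\omega-(1-\nu)\alpha^n\eps\,t\qquad\mbox{for }t<\min(t_0,T^*).
\]
We choose $r$ with $r^\omega<(1-\nu)\alpha^n\eps\,t_0$. Then $T^*<t_0$. From here on, constants may depend on all the parameters. By Lemma \ref{lem:outer} and \eqref{decay},
\[
\min\big(c,\,m(t)+c_0|y|^\sigma\big)\le\theta(t,y)\le C\qquad\mbox{on }[0,T^*)\times\bbr.
\]
As $m$ is decreasing, \eqref{criterion} forces $m(t)\to0$ as $t\uparrow T^*$. This is (ii).

For $|y|\le1$ we have $\rho\ge c|y|^{\sigma/\alpha}$, and so $|x|=\int_0^{|y|}v\le C|y|^{1-\sigma/\alpha}$. These two bounds give (iii).

By construction, $|\partial_y^i\theta_0|\le C_i|y|^{\sigma-i}$ for $i\ge1$. At $t=0$ we have $\partial_x=\rho_0\partial_y$, and $|x|$ is comparable to $|y|$. This yields the pointwise bounds in (i). In a smooth dyadic decomposition of $\rho_0-\rho_0(0)$ near the origin, the piece supported where $|x|\sim2^{-l}$ then has $H^s$ norm at most $C2^{-l(\sigma+1/2-s)}$ for $s\ge0$. These norms are summable when $s<\sigma+1/2$. Theorem \ref{thm:vacuum} is proved.

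\begin{proof}[Proof of Corollary \ref{cor}]
Let $\alpha\le\gamma$ and $s\ge\frac12+\sigma_c(\alpha)$. Sobolev embedding gives \eqref{H-} if $\alpha<1$. If $\alpha>1$, it gives $h_0\in C^{\frac{\alpha-1}{\alpha+1}}$ and hence \eqref{H+}. If $\alpha=1$, then $h_0-\bar u\in H^{1/2}$, since multiplication by $1/\rho_0$ is bounded on $L^2$ and on $H^1$. By the Cauchy-Schwarz inequality, the left-hand side of \eqref{H+} is at most twice the Gagliardo seminorm of $h_0-\bar u$ plus $2\|\bar u\|_{L^\infty}$. So Theorem \ref{thm:global} applies in all cases.

Conversely, if $1\le s<\frac12+\sigma_c(\hat\alpha)$, then $\alpha>1/2$, and Theorem \ref{thm:vacuum} with $s-\frac12<\sigma<\sigma_c(\hat\alpha)$ gives a counterexample. This proves (i).

Part (ii) follows from (i) when $\alpha\le1$. When $\alpha>1$ we have $\sigma_c(\hat\alpha)>1$, so global existence fails for all $s\le3/2$.
\end{proof}

\appendix
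\section{Proof of Lemma \ref{lem:higher}}\label{app}

(i) Since $\partial_x=\rho\partial_y$ and $\rho$ lies between positive constants on $[0,T]$, it suffices to prove \eqref{class} in the variable $y$. We regard $\bar u$ as a function of $y$ and argue by induction. Assume that \eqref{class} holds for some $k\ge1$ and that the data are in $H^{k+1}$.

Multiplication by $P'(\theta(t))$ is bounded on $H^k$, uniformly in $t$. By \eqref{Psi},
\[
(h-\bar u)_t=-P'(\theta)(h-\bar u)+P'(\theta)(u-\bar u),\qquad h_0-\bar u\in H^k.
\]
Hence $h-\bar u$, and with it $\theta_y=h-u$, belongs to $L^\infty(0,T;H^k)$. So do $a_y$ and $p_y$. Then $z=\partial_y^ku$ satisfies
\[
z_t-az_{yy}=\partial_y^k(a_yu_y-p_y)+[\partial_y^k,a]u_{yy}\in L^2(0,T;L^2),\qquad z(0)\in H^1.
\]
The coefficient $a$ is Lipschitz in $y$ and bounded below. Linear parabolic theory \cite{LSU} gives $z\in L^\infty(0,T;H^1)\cap L^2(0,T;H^2)$, which completes the induction.

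\smallskip
(ii) For a strong solution, $\theta_y,u_y\in L^\infty(0,T;L^2)$ and $\theta_t,u_t\in L^2(0,T;L^2)$. So $\theta$, $u$, $a$ and $p$ are H\"older continuous on $[0,T]\times\bbr$. The potential solves
\[
\Phi_t-a\Phi_{yy}=-p,
\]
and $\Phi_{yy}(0,\cdot)=v_0\partial_xu_0$ is H\"older continuous. By the Schauder theory \cite[Chapter IV]{LSU}, applied after a cut-off in $y$, the functions $\Phi_t=w$ and $\Phi_{yy}=u_y$ are locally H\"older continuous up to $t=0$. The same is then true of $\theta_t=-au_y$, and of $a_t$ and $p_t$.

Consequently, the difference quotients of $\Phi$ in time solve parabolic equations whose coefficients and right-hand sides are locally bounded in a H\"older space. The interior Schauder estimate shows that $w_y$ and $w_{yy}$ are continuous for $t>0$.

Finally, the equation for $h$ in \eqref{Psi} is a linear ordinary differential equation with continuous coefficients. So $h$ and $\theta_y$ are continuous on $[0,T]\times O$. Since $u_y=(w+p)/a$, it follows that $u_{yy}$ is continuous on $(0,T]\times O$. \qed

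\end{document}
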